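\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Eq}{\mathcal{E}}
\newcommand{\Op}{\mathcal{O}_{\prec}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\diag}{diag}

\title{\Large\bfseries Debiased Inference for Strategic Network Formation with Fixed Effects and Unknown Equilibrium Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Bias corrections for fixed effects estimators in networks assume that pairs of agents act independently. We drop this assumption and study one dense network formed in a complete-information game with strategic complementarities, such as a taste for friends in common, and with agent fixed effects. Under a stability condition, we derive a Gaussian expansion of the logit and probit estimators that holds simultaneously for all equilibria. It contains explicit incidental parameter, Nickell-type, and simultaneity biases, and a fourth term caused by equilibrium selection. All four are of the order of the standard error. We remove the first three and bound the fourth by a formula for the gap between the least and the greatest equilibrium. The resulting confidence intervals shrink at the parametric rate, are valid under every selection rule, and require no equilibrium computation. If the least or the greatest equilibrium is played, the debiased estimator is asymptotically normal and correctly centered. Finally, we show that no estimator can remove the selection term in general, even with exponentially many independent copies of the network.
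\end{abstract}

\section{Introduction}

It has been known since Neyman and Scott (1948) and Nickell (1981) that estimating many fixed effects distorts inference on common parameters. For networks, this distortion is now well understood as long as pairs of agents act independently given the effects. Czarnowske and Stammann (2025) give a general treatment of that case, for bipartite, directed, and undirected network panels. Independence across pairs, however, excludes the mechanism that network researchers most often want to measure. In their own application, for instance, a central question is whether two countries are more likely to trade when they share a partner.

When links respond to other links in the same network, the data are an equilibrium of a game. The regressors are endogenous, all observations depend on each other, and the model does not say which of many equilibria is observed. This paper develops inference at the parametric rate for such games with agent fixed effects. We consider one dense network with $N$ agents and $n=N(N-1)/2$ pairs, in which links are strategic complements.

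We make three contributions. First, we find the asymptotic distribution of the ordinary fixed effects estimator that treats network statistics as regressors (Theorem \ref{thm:expansion}). Its error is the sum of a Gaussian term, three explicit biases, and a selection term, all of order $n^{-1/2}$. Only the last depends on which equilibrium is played. To control it, we show that the least and the greatest equilibrium differ in a number of links of order $N$, and we compute this number, and the location of these links, to first order.

Second, we turn the expansion into feasible inference (Theorem \ref{thm:inference}). We subtract the three biases and widen the Wald interval by a plug-in bound on the selection term. The interval has length of order $n^{-1/2}$ and remains valid even if the equilibrium is chosen by an adversary who sees all shocks. If the least or the greatest equilibrium is known to be played, no widening is needed.

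Third, we show that the selection term cannot be corrected by any method (Theorem \ref{thm:lower}). In a simple design, two parameter values at distance of order $1/N$ generate, under suitable selection rules, distributions that are exponentially close. Repeated observation of the network therefore does not help. This contrasts with Czarnowske and Stammann (2025), where biases of order $1/N$ can be estimated precisely enough to attain the rate $\sqrt{nT}$ with $T$ periods.

\paragraph{Related literature.} Fern\'andez-Val and Weidner (2016), Graham (2017), and Dzemski (2019) derive and correct the incidental parameter bias under conditional independence. Dzemski (2019) and Pelican and Graham (2020) test the hypothesis of no strategic interaction in the presence of fixed effects. Dano, Graham, and Sbai Sassi (2026) study transitivity in a dynamic model. For complete-information games without fixed effects, Miyauchi (2016), de Paula, Richards-Shubik, and Tamer (2018), and Sheng (2020) obtain bounds, and Leung and Moon (2019) and Menzel (2021) prove central limit theorems for network moments. Miyauchi (2016) brackets all equilibria between the extremal ones, as we do.

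Three papers are closest to ours. Graham and Pelican (2023) show how to simulate the likelihood of large supermodular games, including network games with fixed effects, when the least equilibrium is played. Gao, Li, and Xu (2026) describe the combination of fixed effects and strategic interaction as an open problem. They derive bounds and point identification results, with primitive conditions for sparse networks. Gao and Li (2026) obtain finite-sample valid inference from inequalities that hold for any density and any selection rule. To our knowledge, a limit distribution, a bias correction, and intervals of parametric length have not been available for dense games with fixed effects, even when the selection rule is known.

Our proofs borrow two ideas from other fields. The reaction of a link's own index to that link is an analogue of the Onsager term in Thouless, Anderson, and Palmer (1977). The exact moment condition for the least equilibrium in Lemma \ref{lem:resid} is a relative of identities for the final size of an epidemic (Ball 1986) and of the martingale used for bootstrap percolation by Janson et al.\ (2012).

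\paragraph{Outline.} Section \ref{sec:model} describes the game and the estimator. Section \ref{sec:theory} contains the results, and Section \ref{sec:conclusion} discusses their limits. All proofs are in the Appendix.

\paragraph{Notation.} We condition throughout on the covariates and the fixed effects. Limits are for $N\to\infty$, and wpa1 stands for ``with probability approaching one''. The symbol $^\top$ denotes transposition, primes on functions denote derivatives, and $\iota$ is a vector of ones. Inequalities and scalar functions apply to vectors entry by entry. For matrices, $\|\cdot\|_\infty$ and $\|\cdot\|_1$ are the largest absolute row and column sums.

\section{Data Structure, Model, and Estimator}\label{sec:model}

\subsection{Data Structure}

We observe one undirected network $Y\in\{0,1\}^{\mathcal D}$, where $\mathcal D$ is the set of the $n$ unordered pairs (dyads) of $N$ agents. A dyad is written $e$ or $ij$. The $n\times N$ dummy matrix $D$ is defined by $(D\alpha)_{ij}=\alpha_i+\alpha_j$.

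\subsection{Model}

In a network $y$, the joint surplus of $i$ and $j$ from their link is $\pi_{ij}(y)-\varepsilon_{ij}$, where $\varepsilon_{ij}$ is a shock and
\begin{equation}\label{eq:index}
\pi_{ij}(y)\coloneqq x_{ij}(y)^\top\beta^0+\alpha_i^0+\alpha_j^0,\qquad
x_{ij}(y)\coloneqq\frac1N\sum_{k\ne i,j}s_{ijk}(y_{ik},y_{jk}).
\end{equation}
The functions $s_{ijk}\colon\{0,1\}^2\to\mathbb R^K$ are known and satisfy $s_{ijk}(a,b)=s_{jik}(b,a)$. They may depend on covariates in any way, and constant functions give exogenous regressors. The relation between covariates and effects is unrestricted. A network $y$ is \emph{pairwise stable} with transfers, or an \emph{equilibrium}, if
\begin{equation}\label{eq:stable}
y_e=\ind\{\varepsilon_e\le\pi_e(y)\}\qquad\text{for all }e\in\mathcal D.
\end{equation}

\begin{example}[Transitivity]\label{ex:trans}
Let $\pi_{ij}(y)$ contain exogenous homophily terms and the term $\gamma N^{-1}\sum_k y_{ik}y_{jk}$, with $\gamma\ge0$. For $\gamma=0$ and logistic shocks, this is the model of Graham (2017).
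\end{example}

\begin{example}[Economies of Scope]\label{ex:scope}
Split the agents into two groups $\mathcal I_1,\mathcal I_2$ of size $N/2$, and let $K=1$. Put $x_{ij}(y)=N^{-1}\sum_{k\in\mathcal I_2\setminus\{j\}}y_{ik}$ for $i\in\mathcal I_1$ and $j\in\mathcal I_2$, and $x_{ij}(y)=0$ within groups. For $\beta^0>0$, a link into the second group is worth more to an agent who has many such links.
\end{example}

\subsection{Fixed Effects Estimator}

Let $F$ be the distribution function of the shocks, and let $\ell(y,\pi)\coloneqq y\log F(\pi)+(1-y)\log(1-F(\pi))$. For a network $y$, define
\begin{equation}\label{eq:est}
(\hat\beta(y),\hat\alpha(y))\coloneqq\arg\max_{\beta,\alpha}\sum_{ij\in\mathcal D}\ell\big(y_{ij},\,x_{ij}(y)^\top\beta+\alpha_i+\alpha_j\big),
\end{equation}
and let $\hat\pi(y)$ be the fitted index. This is a standard logit or probit regression. Its criterion is not the likelihood of the game.

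\section{Asymptotic Theory}\label{sec:theory}

\subsection{Assumptions}

Extend each $s_{ijk}$ to a function that is affine in each argument, and let $q_{ijk}\in\mathbb R^K$ be the coefficient on the product of the arguments. Write $J(y)$ for the $n\times n$ Jacobian of $y\mapsto\pi(y)$, and $J_l(y)$ for that of the $l$-th regressor. Let $\Phi(y)\coloneqq F(\pi(y))$. A \emph{mean-field solution} is a vector $p\in[0,1]^{\mathcal D}$ with $p=\Phi(p)$. Given $p$, put $\bar\pi\coloneqq\pi(p)$, $J\coloneqq J(p)$, $J_l\coloneqq J_l(p)$, and $\sigma_e^2\coloneqq p_e(1-p_e)$.

Let $f\coloneqq F'$, $h\coloneqq f/(F(1-F))$, and $\omega\coloneqq hf$. A subscript $e$ on these functions or their derivatives means evaluation at $\bar\pi_e$. With $\Lambda\coloneqq\diag(f_e)$, $\Omega\coloneqq\diag(\omega_e)$, and $X(y)$ the matrix with rows $x_e(y)^\top$, define
\[
Q\coloneqq D(D^\top\Omega D)^{-1}D^\top,\qquad \ddot X\coloneqq(I-Q\Omega)X(p),\qquad W\coloneqq n^{-1}\ddot X^\top\Omega\ddot X.
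\]
The rows of $\ddot X$ are $\ddot x_e^\top$.

\begin{assumption}[Sampling and Regularity Conditions]\label{ass:reg}
The dimension $K$, the distribution $F$, and a constant $C_0$ are fixed. Everything else may vary with $N$.
\begin{enumerate}[(i)]
\item Sampling: The shocks are independent with distribution $F$. The function $F$ is four times continuously differentiable, $f>0$, and $\log F$ and $\log(1-F)$ have negative second derivatives.
\item Boundedness: The entries of $s_{ijk}$, $\beta^0$, and $\alpha^0$ are at most $C_0$ in absolute value.
\item Complementarity: Each $s_{ijk}^\top\beta^0$ is nondecreasing in both arguments.
\item Stability: There is a mean-field solution $p$ for which $G\coloneqq\sum_{t\ge0}(J\Lambda)^t$ satisfies $\|G\|_\infty\le C_0$.
\item Non-collinearity: The smallest eigenvalue of $W$ is at least $1/C_0$.
\end{enumerate}
\end{assumption}

Let $\eta>0$ be a sufficiently small constant, depending only on $(K,F,C_0)$ and chosen in Lemma \ref{lem:loc}. Let $\Eq$ be the set of equilibria $y$ with $\|\pi(y)-\bar\pi\|_\infty\le\eta$.

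\begin{assumption}[Selection]\label{ass:sel}
$Y\in\Eq$ wpa1. The choice of $Y$ may depend on all shocks and on further randomization.
\end{assumption}

Assumption \ref{ass:sel} only fixes the mean-field solution around which the network forms. The next result shows that it often places no restriction on selection.

\begin{proposition}[Primitive Conditions]\label{prop:prim}
Let Assumption \ref{ass:reg} (i)--(iii) hold.
\begin{enumerate}[(i)]
\item If $\sup f\cdot\sup_{y\in[0,1]^{\mathcal D}}\|J(y)\|_\infty\le1-1/C_0$, then Assumption \ref{ass:reg} (iv) holds, and wpa1 $\Eq$ contains every equilibrium.
\item Let Assumption \ref{ass:reg} (iv) hold. If $\|\pi(\Phi^t(0))-\bar\pi\|_\infty\le\eta/2$ for some fixed $t$, then wpa1 $\Eq$ contains the least equilibrium. The same holds for $\Phi^t(\iota)$ and the greatest equilibrium. If both conditions hold, then wpa1 $\Eq$ contains every equilibrium.
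\item Suppose there are finitely many types of agents, whose shares have positive limits. Let $\beta^0$ be fixed, and let $s_{ijk}$ and $\alpha_i^0-c/2$ depend only on types. Then, for almost every intercept $c$, some $C_0$, and all large $N$, the least mean-field solution satisfies Assumption \ref{ass:reg} (iv) and the condition on $\Phi^t(0)$ in (ii). The same holds for the greatest solution and $\Phi^t(\iota)$.
\end{enumerate}
\end{proposition}

\begin{remark}[Assumption \ref{ass:reg}]
Part (i) covers logit and probit. Part (ii) makes the network dense. Part (iii) makes the game supermodular. Part (iv) bounds the social multiplier, since $G$ is the response of the mean-field index to a shift in surplus. In Example \ref{ex:trans} with logistic shocks, Proposition \ref{prop:prim} (i) applies for every $\gamma<2$, while (iii) allows interactions of any strength.

Part (v) needs no excluded instrument, because heterogeneity itself supplies the variation. Take Example \ref{ex:trans} with no covariates and two types of equal share. In the limit, and indexing by types, $x_{11}(p)-2x_{12}(p)+x_{22}(p)=\frac12\sum_{k=1}^2(p_{1k}-p_{2k})^2$. This is positive when the two effects differ, so the regressor is not additive.
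\end{remark}

\subsection{A Heuristic Discussion of the Selection Term}

One might expect multiplicity to vanish when the mean-field solution is unique, but it does not. In Example \ref{ex:trans}, if $j$ and $k$ are linked, then each of the links $ij$ and $ik$ raises the other's index by $\gamma/N$. With probability of order $N^{-2}$, each is worth forming only if the other forms. There are of order $N^3$ such pairs, and hence of order $N$ small coordination problems. A selection rule can thus move a sum over dyads by an amount of order $N$. This is also the standard deviation of such a sum.

The size of the effect is governed by a reaction $r_e$: adding the link $e$ triggers other links, which raise the index of $e$ itself. In the least equilibrium, a link forms only if it is worthwhile before this reaction. In the greatest, it survives if it is worthwhile after the reaction. The direct gap in link probabilities is therefore $f_er_e$, and the social multiplier amplifies it to $(\Lambda Gr)_e$. The proofs do not rely on this discussion.

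\subsection{Asymptotic Distribution and Debiased Inference}

Define $K$-vectors $R_e$ and $A_e$, for $e=ij$, by their entries
\begin{align}
R_{e,l}&\coloneqq(J_l\Lambda GJ)_{ee}+\frac1{N^2}\sum_{k\ne i,j}q_{ijk,l}\big(f_{ik}\sigma_{jk}^2\,q_{ikj}+f_{jk}\sigma_{ik}^2\,q_{jki}\big)^\top\beta^0,\label{eq:R}\\
A_{e,l}&\coloneqq(J_l\Lambda GQ)_{ee}.\label{eq:A}
\end{align}
Let $r_e\coloneqq R_e^\top\beta^0$ and $d\coloneqq\Lambda Gr$, and let $m_e^\top$ be the rows of $(I-J^\top\Lambda)\diag(h_e)\ddot X$.

\begin{theorem}[Asymptotic Distribution of $\hat\beta$]\label{thm:expansion}
Let Assumption \ref{ass:reg} hold.
\begin{enumerate}[(i)]
\item Wpa1, $\Eq$ has a least element $Y^-$ and a greatest element $Y^+$. We have $0\le d_e=\bigO(N^{-1})$ and, for all uniformly bounded nonrandom weights $g_e$,
\[
\sum_eg_e(Y_e^+-Y_e^-)=\sum_eg_ed_e+o_P(N).
\]
\item Wpa1, the maximizer in \eqref{eq:est} exists and is unique for all $y\in\Eq$. Uniformly in $y\in\Eq$,
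\[
\sqrt n\,\big(\hat\beta(y)-\beta^0\big)=W^{-1}\big(U+B_1+B_2+B_3+V(y)\big)+o_P(1).
\]
Here $U$ does not depend on $y$, $W^{-1/2}U\xrightarrow{d}\mathcal N(0,I_K)$, and
\begin{align*}
B_1&\coloneqq-\frac1{2\sqrt n}\sum_eh_ef_e'Q_{ee}\,\ddot x_e,\\
B_2&\coloneqq-\frac1{\sqrt n}\sum_e\big\{\omega_eA_e+\omega_e'(A_e^\top\beta^0)\,\ddot x_e\big\},\\
B_3&\coloneqq\frac1{\sqrt n}\sum_e\big\{f_eR_e+\big(f_e'+\omega_e(p_e-\tfrac12)\big)r_e\,\ddot x_e\big\},\\
V(y)&\coloneqq\frac1{\sqrt n}\sum_em_e\Big(y_e-\frac{Y_e^-+Y_e^+}2\Big).
\end{align*}
\item For every fixed $v\in\mathbb R^K$,
\[
\max_{y\in\Eq}|v^\top W^{-1}V(y)|\le\Delta(v)+o_P(1),\qquad V(Y^\pm)=\pm B_4+o_P(1),
\]
where
\[
\Delta(v)\coloneqq\frac1{2\sqrt n}\sum_e|v^\top W^{-1}m_e|\,d_e,\qquad B_4\coloneqq\frac1{2\sqrt n}\sum_e\omega_er_e\,\ddot x_e.
\]
\end{enumerate}
The quantities $B_1,\dots,B_4$ and $\Delta(v)$ are $\bigO(1)$.
\end{theorem}

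\begin{remark}[Theorem \ref{thm:expansion}]
The variance $W^{-1}$ and the incidental parameter bias $B_1$ are those of a model with independent links and exogenous regressors $X(p)$. The Nickell-type bias $B_2$ arises because an agent's estimated effect and her regressors are driven by the same shocks. It can be present even if there is no interaction. The simultaneity bias $B_3$ comes from the response of a dyad's regressors to its own link. In Example \ref{ex:trans},
\[
d_{ij}\ge\gamma^2f_{ij}N^{-2}\sum_k(f_{ik}p_{jk}+f_{jk}p_{ik}).
\]
For fixed $\gamma>0$, the extremal equilibria thus differ in a number of links of exact order $N$.
\end{remark}

The quantities $W$, $B_1,\dots,B_4$, and $\Delta(v)$ are known functions of $(\bar\pi,\beta^0)$, through $p=F(\bar\pi)$ and $G=(I-J\Lambda)^{-1}$. A hat denotes the same function evaluated at $(\hat\pi(y),\hat\beta(y))$. Define
\[
\tilde\beta(y)\coloneqq\hat\beta(y)-n^{-1/2}\,\widehat W^{-1}(\widehat B_1+\widehat B_2+\widehat B_3).
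\]
For $v\ne0$ and $\tau\in(0,1)$, with $z_{1-\tau/2}$ the standard normal quantile, define the interval
\begin{equation}\label{eq:CI}
\mathrm{CI}(y)\coloneqq v^\top\tilde\beta(y)\pm n^{-1/2}\Big\{z_{1-\tau/2}\big(v^\top\widehat W^{-1}v\big)^{1/2}+\widehat\Delta(v)\Big\}.
\end{equation}

\begin{theorem}[Debiased Inference]\label{thm:inference}
Let Assumption \ref{ass:reg} hold. Then $\widehat W-W$, $\widehat B_j-B_j$ for $j\le4$, and $\widehat\Delta(v)-\Delta(v)$ are $o_P(1)$ uniformly in $y\in\Eq$.
\begin{enumerate}[(i)]
\item The length of $\mathrm{CI}(y)$ is $\bigO_P(n^{-1/2})$ uniformly in $y\in\Eq$, and
\[
\liminf_{N\to\infty}\P\big(v^\top\beta^0\in\mathrm{CI}(y)\text{ for all }y\in\Eq\big)\ge1-\tau.
\]
In particular, $\mathrm{CI}(Y)$ is asymptotically valid under every rule that satisfies Assumption \ref{ass:sel}.
\item If $Y=Y^-$ wpa1, then
\[
\sqrt n\,\widehat W^{1/2}\big(\tilde\beta(Y)+n^{-1/2}\,\widehat W^{-1}\widehat B_4-\beta^0\big)\xrightarrow{d}\mathcal N(0,I_K).
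\]
If $Y=Y^+$ wpa1, the same holds with $-\widehat B_4$ in place of $\widehat B_4$.
\end{enumerate}
\end{theorem}

\begin{remark}[Theorem \ref{thm:inference}]
The procedure takes one binary regression and linear algebra with $n\times n$ matrices. It never solves the game or the mean-field equation. Since Assumption \ref{ass:reg} allows arbitrary sequences, validity is uniform over designs and parameters with the same $(K,F,C_0)$. This includes interactions that are zero or close to zero. In Example \ref{ex:trans}, $\Delta(v)=\bigO(\gamma^2)$, so robustness costs little when interactions are weak. If $Y$ may form around any of $M$ mean-field solutions that satisfy Assumption \ref{ass:reg}, with $M$ fixed, then \eqref{eq:CI} remains valid with $\tau/M$ in place of $\tau$, by a union bound.
\end{remark}

\subsection{The Limits of Bias Correction}

It is natural to ask whether a better estimator could learn the selection rule from the data and remove $V(Y)$. In general it cannot.

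\begin{theorem}[Selection Cannot Be Corrected]\label{thm:lower}
Consider Example \ref{ex:scope} with logistic shocks and $\alpha^0=0$, and fix $\beta\in(0,1/20]$. There are $\lambda_0,c>0$ such that the following holds for all $\lambda\in[0,\lambda_0]$ and all large even $N$. Assumption \ref{ass:reg} and the condition of Proposition \ref{prop:prim} (i) hold at $\beta^0=\beta$ and at $\beta^0=\beta+\lambda/N$. Moreover, there is a selection rule for each of the two values such that the two laws of $Y$ are within $e^{-cN}$ in total variation.
\end{theorem}

\begin{remark}[Theorem \ref{thm:lower}]
The two values differ by $\lambda/\sqrt2+o(1)$ on the $\sqrt n$ scale. Hence no estimator has a normalized error with the same limit law under both, even if the effects are known. Now suppose we observe $T\le e^{cN/2}$ independent copies of the network. The joint laws are still within $e^{-cN/2}$. An interval with coverage $1-\tau$ under both laws therefore contains both values, and has length at least $\lambda/N$, with probability at least $1-2\tau-o(1)$. The length of \eqref{eq:CI} is thus of optimal order over the model class, and a network panel does not improve that order.
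\end{remark}

\section{Concluding Remarks}\label{sec:conclusion}

In dense games with complementarities, strategic effects can be estimated from one network at the parametric rate, with fixed effects and without a model of equilibrium selection. The effects and the endogenous regressors cause biases that can be removed analytically. Selection causes a term of the same order that can be bounded but, in general, not removed.

Several questions remain. Our proofs use complementarity and do not cover strategic substitutes, sparse networks, or unstable mean-field solutions. The bound $\Delta(v)$ treats every network between $Y^-$ and $Y^+$ as a possible equilibrium, so its constant is likely conservative. Theorem \ref{thm:lower} is proved for one design. We expect, but have not shown, that it also holds in Example \ref{ex:trans} with $\gamma>0$. Finally, our results are asymptotic, and we have not assessed their accuracy in small networks.

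\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Ball, F. (1986). A unified approach to the distribution of total size and total area under the trajectory of infectives in epidemic models. \emph{Advances in Applied Probability} 18.

Czarnowske, D., and A. Stammann (2025). (Debiased) inference for fixed effects estimators with three-dimensional panel and network data. arXiv:2512.18678.

Dano, K., B. S. Graham, and Y. Sbai Sassi (2026). Homophily and transitivity in dynamic network formation. arXiv:2609.14049.

de Paula, \'A., S. Richards-Shubik, and E. Tamer (2018). Identifying preferences in networks with bounded degree. \emph{Econometrica} 86.

Dzemski, A. (2019). An empirical model of dyadic link formation in a network with unobserved heterogeneity. \emph{Review of Economics and Statistics} 101.

Erd\H{o}s, L., A. Knowles, and H.-T. Yau (2013). Averaging fluctuations in resolvents of random band matrices. \emph{Annales Henri Poincar\'e} 14.

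Fern\'andez-Val, I., and M. Weidner (2016). Individual and time effects in nonlinear panel models with large $N$, $T$. \emph{Journal of Econometrics} 192.

Gao, W. Y., and M. Li (2026). Single-network finite-sample inference in strategic network formation models. arXiv:2607.27505.

Gao, W. Y., M. Li, and Z. Xu (2026). Tractable identification of strategic network formation models with unobserved heterogeneity. arXiv:2603.08634.

Graham, B. S. (2017). An econometric model of network formation with degree heterogeneity. \emph{Econometrica} 85.

Graham, B. S., and A. Pelican (2023). Scenario sampling for large supermodular games. arXiv:2307.11857.

Janson, S., T. \L uczak, T. Turova, and T. Vallier (2012). Bootstrap percolation on the random graph $G_{n,p}$. \emph{Annals of Applied Probability} 22.

Leung, M. P., and H. R. Moon (2019). Normal approximation in large network models. Working paper.

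Menzel, K. (2021). Central limit theory for models of strategic network formation. Working paper.

Miyauchi, Y. (2016). Structural estimation of pairwise stable networks with nonnegative externality. \emph{Journal of Econometrics} 195.

Neyman, J., and E. L. Scott (1948). Consistent estimates based on partially consistent observations. \emph{Econometrica} 16.

Nickell, S. (1981). Biases in dynamic models with fixed effects. \emph{Econometrica} 49.

Pelican, A., and B. S. Graham (2020). An optimal test for strategic interaction in social and economic network formation between heterogeneous agents. NBER working paper.

Sheng, S. (2020). A structural econometric analysis of network formation games through subnetworks. \emph{Econometrica} 88.

Thouless, D. J., P. W. Anderson, and R. G. Palmer (1977). Solution of `Solvable model of a spin glass'. \emph{Philosophical Magazine} 35.

Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.
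\par}

\appendix
\numberwithin{equation}{section}
\begin{center}\LARGE\bfseries Appendix\end{center}

\section{Notation and Definitions}

\paragraph{Orders.} Constants $c,C>0$ may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\bigO(N^{-k})$ for every $k$. Following Erd\H{o}s, Knowles, and Yau (2013), we write $Z\prec b$, or $Z=\Op(b)$, if $|Z|\le N^\kappa b$ w.o.p.\ for every $\kappa>0$. Such bounds are uniform in nonrandom indices, so they hold for polynomially many indices at once. For vectors they refer to every entry. \emph{Every bound that involves $y\in\Eq$, including $o_P$ bounds, refers to the maximum over $\Eq$.} The letter $g$ denotes uniformly bounded nonrandom weights.

We use the Hoeffding, Bernstein, and Efron--Stein inequalities and two further facts. A monotone map of $\{0,1\}^{\mathcal D}$ into itself has a least and a greatest fixed point, obtained by iteration from $0$ and from $\iota$. A symmetric $N\times N$ matrix with independent, centered, uniformly bounded entries on and above the diagonal has spectral norm $\Op(N^{1/2})$ (Vershynin 2018, Corollary 4.4.8).

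\paragraph{Local matrices.} Let $\|M\|_{\rm loc}$ be the least $C$ such that $|M_{ee'}|\le C/N$ when $e$ and $e'$ have an agent in common, and $|M_{ee'}|\le C/N^2$ otherwise. We call $M$ \emph{local} if $\|M\|_{\rm loc}=\bigO(1)$. The Jacobians are local, and $J(y)\ge0$.

\paragraph{Fluctuations.} Let $y^*\coloneqq\ind\{\varepsilon\le\bar\pi\}$ and $\xi\coloneqq y^*-p$. The $\xi_e$ are independent and centered, with variances $\sigma_e^2$. A \emph{statistic} $z$ is either the index $\pi$ or one of the $K$ regressors. We write $J_z$, $q^z$, $R^z$, and $A^z$ for the corresponding quantities, so that $R^\pi=r$ and $A_e^\pi=A_e^\top\beta^0$. Statistics are quadratic:
\begin{equation}\label{eq:quad}
z(y+u)=z(y)+J_z(y)u+\Psi_z(u),\qquad\Psi_z(u)_{ij}\coloneqq\frac1N\sum_kq^z_{ijk}u_{ik}u_{jk}.
\end{equation}
For $y\in\Eq$, define
\[
a\coloneqq y-y^*,\quad\tilde z\coloneqq z(y)-z(p),\quad\delta\coloneqq\pi(y)-\bar\pi,\quad\rho\coloneqq y-F(\pi(y)),\quad\chi\coloneqq\hat\pi(y)-\pi(y).
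\]
We will approximate $\delta$, $\tilde z$, and $\chi$ by functions of $\xi$ alone. With $\zeta^z\coloneqq z(y^*)-z(p)=J_z\xi+\Psi_z(\xi)$, these are
\[
\delta^\circ\coloneqq G\zeta^\pi,\qquad z^\circ\coloneqq\zeta^z+J_z\Lambda\delta^\circ,\qquad\chi^\circ\coloneqq Q\diag(h_e)\xi.
\]
Note that $\pi^\circ=\delta^\circ$. Let $w\coloneqq G\iota$. Then
\begin{equation}\label{eq:w}
\iota\le w\le C_0\iota,\qquad J\Lambda w=w-\iota.
\end{equation}
The score of dyad $e$ at the estimates is $\hat\ell_e\coloneqq h(\hat\pi_e)(y_e-F(\hat\pi_e))$. If $\delta,\chi\prec N^{-1/2}$, Taylor's theorem gives, with the subscript $e$ omitted,
\begin{equation}\label{eq:score}
\hat\ell=h\rho-\omega\chi+h'(\delta+\chi)\rho+\tfrac12h''(\delta+\chi)^2\rho-\omega'\delta\chi-(h'f+\tfrac12hf')\chi^2+\Op(N^{-3/2}).
\end{equation}

\paragraph{Regular functions.} For a function $c(\xi)$ and a set $S$ of dyads, let $c^S$ be its value after setting $\xi_e=0$ for $e\in S$. We call $c$ \emph{$i$-regular} if $c\prec1$ and $c-c^S\prec N^{-1/8}$ for every nonrandom set $S$ of at most $N^{3/4}$ dyads that contain $i$. We call it \emph{regular} if this holds for all $i$. Both properties are preserved by products of two functions, and by linear combinations of polynomially many functions whose nonrandom coefficients have bounded absolute sum.

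By Hoeffding's inequality, the functions
\begin{equation}\label{eq:basic}
N^{-1/2}\sum_{k\ne i,j}P_k(\xi_{ik},\xi_{jk})\qquad\text{and}\qquad N^{1/2}(M\xi)_e
\end{equation}
are regular if $M$ is local and the $P_k$ are multilinear polynomials with bounded coefficients and no constant term. Indeed, $c-c^S$ is then a sum of at most $N^{3/4}$ independent centered terms of size $\bigO(N^{-1/2})$. Together with Lemma \ref{lem:matrix}, this shows that the entries of $N^{1/2}\delta^\circ$, $N^{1/2}z^\circ$, and $N^{1/2}\chi^\circ$ are regular.

\section{Statements Required for the Proofs of Theorems \ref{thm:expansion} and \ref{thm:inference}}

Assumption \ref{ass:reg} is in force in all lemmas. Their proofs are in Appendix \ref{app:lemmas}.

\begin{lemma}[Local Matrices]\label{lem:matrix}
We have $\|M\|_1+\|M\|_\infty\le C\|M\|_{\rm loc}$ and $\|M_1M_2\|_{\rm loc}\le C\|M_1\|_{\rm loc}\|M_2\|_{\rm loc}$. The matrices $G-I$ and $Q$ are local. The vectors $\ddot x_e$, $m_e$, $NR_e$, $NA_e$ and the numbers $Nd_e$ are uniformly bounded, and $d\ge0$.
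\end{lemma}

The \emph{clipped game} is \eqref{eq:stable} with $\pi_e(y)$ replaced by its projection $\pi_e^{\rm c}(y)$ onto $[\bar\pi_e-\eta,\bar\pi_e+\eta]$. It is monotone. From now on, $Y^-$ and $Y^+$ denote its least and greatest equilibria.

\begin{lemma}[Localization]\label{lem:loc}
For small enough $\eta$, w.o.p.\ the equilibria of the clipped game are exactly the elements of $\Eq$, and all of them satisfy $\|\delta\|_\infty\le CN^{-1/2}\log N$.
\end{lemma}

\begin{lemma}[Sums over the Dyads of One Agent]\label{lem:row}
Let $c_k$ and $N^{1/2}u_{ik}$, $k\ne i$, be $i$-regular, and put $a_e(u)\coloneqq\ind\{\varepsilon_e\le\bar\pi_e+u_e\}-y_e^*$. Then
\begin{enumerate}[(i)]
\item $\sum_kc_k\xi_{ik}\prec N^{7/8}$;
\item $\#\{k\colon|\varepsilon_{ik}-\bar\pi_{ik}-u_{ik}|\le N^{-5/8+\kappa}\}\prec N^{3/8+\kappa}$ for every small $\kappa>0$;
\item $\sum_kc_k\big(a_{ik}(u)-f_{ik}u_{ik}\big)\prec N^{3/8}$.
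\end{enumerate}
\end{lemma}

\begin{lemma}[Linearization of All Equilibria]\label{lem:lin}
For $y\in\Eq$, every statistic $z$, and $i$-regular $c_k$,
\begin{enumerate}[(i)]
\item $\tilde z-z^\circ\prec N^{-5/8}$ and $\|Y^+-Y^-\|_1\prec N^{11/8}$;
\item $\sum_kc_k(a_{ik}-f_{ik}\delta^\circ_{ik})$ and $\sum_kc_k(\rho_{ik}-\xi_{ik})$ are $\Op(N^{3/8})$, and $\sum_kc_k\rho_{ik}\prec N^{7/8}$;
\item $\sum_k|a_{ik}|$, $\sum_k|\rho_{ik}-\xi_{ik}|$, $\sum_kg_k\rho_{ik}$, and $\sum_kg_k(y_{ik}-p_{ik})$ are $\Op(N^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Second-Order Sums]\label{lem:second}
Let $y\in\Eq$, and let each of $u$ and $v$ be $\chi^\circ$ or one of the $z^\circ$. Then
\begin{enumerate}[(i)]
\item $\sum_eg_eu_ev_e=\sum_eg_e\E[u_ev_e]+o_P(N)$, where $\E[z_e^\circ\chi_e^\circ]=A_e^z$ and $\E[(\chi_e^\circ)^2]=Q_{ee}$;
\item $\sum_eg_e\rho_eu_ev_e\prec N^{7/8}$;
\item $\sum_eg_e\rho_e\chi_e^\circ=\sum_eg_ef_eQ_{ee}+o_P(N)$;
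\item $\sum_eg_e\rho_e\tilde z_e=\sum_eg_e\sigma_e^2R_e^z+o_P(N)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Residual Sums]\label{lem:resid}
We have
\begin{align}
g^\top\rho(Y^-)&=g^\top\xi-\textstyle\sum_eg_ep_ef_er_e+o_P(N),\label{eq:low}\\
g^\top\rho(Y^+)&=g^\top\xi+\textstyle\sum_eg_e(1-p_e)f_er_e+o_P(N),\label{eq:high}\\
g^\top\rho(y)&=g^\top\rho(Y^-)+g^\top(I-\Lambda J)(y-Y^-)+\Op(N^{7/8})\quad\text{for }y\in\Eq.\label{eq:mid}
\end{align}
\end{lemma}

\begin{lemma}[Preliminary Rates]\label{lem:rates}
W.o.p., the maximizer in \eqref{eq:est} exists and is unique for all $y\in\Eq$. Moreover,
\[
\chi\prec N^{-1/2},\quad\hat\beta-\beta^0\prec N^{-5/8},\quad\|\chi-\chi^\circ\|_1\prec N^{11/8},\quad\textstyle\sum_eg_e\rho_e(\chi_e-\chi_e^\circ)\prec N^{7/8}.
\]
\end{lemma}

\section{Proofs of Theorems \ref{thm:expansion}--\ref{thm:lower} and Proposition \ref{prop:prim}}

\subsection{Proof of Theorem \ref{thm:expansion}}

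\emph{Part (i).} Lemmas \ref{lem:matrix} and \ref{lem:loc} give the extremal elements and the orders of $d$, $B_1,\dots,B_4$, and $\Delta(v)$. Lemma \ref{lem:resid} with $y=Y^+$ gives
\begin{equation}\label{eq:gap}
g^\top(I-\Lambda J)(Y^+-Y^-)=g^\top\Lambda r+o_P(N).
\end{equation}
The matrix $(I-\Lambda J)^{-1}=I+\Lambda GJ$ has bounded column sums, so we may replace $g^\top$ by $g^\top(I-\Lambda J)^{-1}$. Since $(I-\Lambda J)^{-1}\Lambda=\Lambda G$, the claim follows.

\emph{Part (ii).} Let $b\coloneqq\hat\beta-\beta^0$ and $\tilde X\coloneqq X(y)-X(p)$. The columns of $X(y)-\ddot X-\tilde X$ lie in the range of $D$. The first-order conditions therefore imply $\sum_e(\ddot x_e+\tilde x_e)\hat\ell_e=0$. Also, $\ddot X^\top\Omega D=0$ and Lemma \ref{lem:rates} give
\[
\ddot X^\top\Omega\chi=nWb+\ddot X^\top\Omega\tilde Xb=nWb+\Op(N^{7/8}).
\]
Insert \eqref{eq:score} into the first-order conditions. Terms with three or more factors among $\tilde x,\delta,\chi$ sum to $\Op(N^{1/2})$. In terms with two such factors, we may replace them by $x^\circ,\delta^\circ,\chi^\circ$ at a cost of $\Op(N^{7/8})$, by Lemmas \ref{lem:lin} (i) and \ref{lem:rates}. Those terms that also contain $\rho$ are then negligible by Lemma \ref{lem:second} (ii). Lemmas \ref{lem:second} and \ref{lem:rates} evaluate the rest:
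\begin{align}
nWb={}&\sum_eh_e\rho_e\ddot x_e+\sum_e\big(h_e\sigma_e^2R_e-\omega_eA_e\big)\nonumber\\
&+\sum_e\ddot x_e\Big\{h_e'\sigma_e^2r_e+h_e'f_eQ_{ee}-\omega_e'A_e^\top\beta^0-(h_e'f_e+\tfrac12h_ef_e')Q_{ee}\Big\}+o_P(N).\label{eq:collect}
\end{align}
Let $U\coloneqq n^{-1/2}\sum_eh_e\xi_e\ddot x_e$. Apply \eqref{eq:low}, \eqref{eq:mid}, and \eqref{eq:gap} with $g_e$ equal to each entry of $h_e\ddot x_e$. This yields
\[
\sum_eh_e\rho_e\ddot x_e=\sqrt n\,\big(U+V(y)\big)+\sum_e\omega_e(\tfrac12-p_e)r_e\ddot x_e+o_P(N).
\]
Substitute this into \eqref{eq:collect}, and use $h\sigma^2=f$ and $h'\sigma^2=f'-\omega(1-2p)$. This gives the expansion. The summands of $U$ are independent, centered, and bounded, and $\mathrm{Var}(U)=W$. Lindeberg's theorem gives the normal limit.

\emph{Part (iii).} For $y\in\Eq$, we have $|y_e-(Y_e^-+Y_e^+)/2|=(Y_e^+-Y_e^-)/2$. The first claim follows from (i) with $g_e=|v^\top W^{-1}m_e|$. The second is \eqref{eq:gap} with $g_e$ equal to each entry of $h_e\ddot x_e$.\hfill$\square$

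\subsection{Proof of Theorem \ref{thm:inference}}

By Lemmas \ref{lem:loc} and \ref{lem:rates}, $\nu\coloneqq\|\hat\pi-\bar\pi\|_\infty+\|\hat\beta-\beta^0\|_2\prec N^{-1/2}$. The entries of $p$, of $X(p)$, and of all diagonal weights are estimated with error $\bigO(\nu)$. The Jacobians are estimated with error $\bigO(\nu)$ in $\|\cdot\|_{\rm loc}$. By Lemma \ref{lem:matrix} and the identities
\[
\widehat G-G=\sum_{t\ge1}\big\{G(\widehat J\widehat\Lambda-J\Lambda)\big\}^tG,\qquad\widehat Q-Q=-\widehat Q(\widehat\Omega-\Omega)Q,
\]
the same is true of $G$ and $Q$. Here the series converges w.o.p., and $\widehat Q$ is local because the proof of Lemma \ref{lem:matrix} uses only upper and lower bounds on the weights. It follows that $\ddot x_e$, $m_e$, $NQ_{ee}$, $NR_e$, $NA_e$, and $Nd_e$ are estimated with error $\bigO(\nu)$, uniformly in $e$. This proves consistency and the bound on the length.

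Theorem \ref{thm:expansion} (ii) now gives $\sqrt n(\tilde\beta(y)-\beta^0)=W^{-1}(U+V(y))+o_P(1)$. By Theorem \ref{thm:expansion} (iii),
\[
\max_{y\in\Eq}\sqrt n\,|v^\top(\tilde\beta(y)-\beta^0)|\le|v^\top W^{-1}U|+\Delta(v)+o_P(1).
\]
The variable $v^\top W^{-1}U$ is asymptotically normal, and its variance $v^\top W^{-1}v$ is bounded away from zero. This proves (i). Part (ii) follows from $V(Y^\pm)=\pm B_4+o_P(1)$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:lower}}

Put $M\coloneqq N/2$, $\beta_0\coloneqq\beta$, and $\beta_1\coloneqq\beta+\lambda/N$, with $\lambda\le1/100$. The contraction condition is immediate. By symmetry, $X(p)$ is the indicator of cross-group dyads times a constant that is bounded away from zero. The unweighted projection of this indicator on the range of $D$ is a constant that tends to $1/2$. This gives non-collinearity.

Within-group links are independent of everything else and have the same law under both values. The cross-group links form $M$ independent games, one for each $i\in\mathcal I_1$. It suffices to treat one of them, with an exponentially small error. We use rules that are symmetric in $\mathcal I_2$, so that the set of links is uniform given its size. We therefore only need to match the laws of the size.

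\emph{Step 1: The least equilibrium.} For $t\in\{0,1\}$, let $Z_t$ be the size of the least equilibrium under $\beta_t$, and let $P_t(k)\coloneqq\P(Z_t=k)$. With common shocks, $Z_0\le Z_1$. By iteration from the empty set, a given set of size $k$ is the least equilibrium if and only if two conditions hold. First, its ordered shocks satisfy $\varepsilon_{(l)}\le\beta_t(l-1)/N$ for all $l\le k$. Second, all other shocks exceed $\beta_tk/N$. Let $\vartheta_k$ be the probability of the first condition, and let $F_k\coloneqq F(\beta_tk/N)\ge1/2$. Then $P_t(k)=\binom Mk\vartheta_k(1-F_k)^{M-k}$.

Adding one shock below $\beta_tk/N$ preserves the first condition, so $\vartheta_{k+1}\ge F_k\vartheta_k$. The logistic hazard rate lies in $[1/2,1]$ on $[0,\infty)$. Hence, for $k\le k_0\coloneqq\lfloor3M/4\rfloor-1$,
\begin{equation}\label{eq:ratio}
\frac{P_t(k+1)}{P_t(k)}\ge\frac{M-k}{k+1}\,\frac{F_k}{1-F_k}\Big(\frac{1-F_{k+1}}{1-F_k}\Big)^{M-k-1}\ge\frac{e^{-\beta_t/2}}3\ge\frac14.
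\end{equation}

\emph{Step 2: The mass that must be moved.} Given the least equilibrium under $\beta_0$, of size $k$, the other shocks are independent and conditioned to exceed $\beta_0k/N$. If $Z_1>k+j$, then one of them exceeds this level by at most $\lambda/N$, and $j$ further ones exceed it by at most $(\lambda+\beta_1j)/N$. Since $\binom Mj\le(eM/j)^j$ and $\lambda+\beta_1\le1/12$,
\[
\P(Z_1>k+j\mid Z_0=k)\le\frac{M\lambda}N\binom Mj\Big(\frac{\lambda+\beta_1j}N\Big)^j\le\frac\lambda2\,8^{-j},\qquad j\ge0.
\]
In particular, $P_1(k)\ge P_0(k)/2$. Let $\psi(k)\coloneqq\P(Z_0\le k<Z_1)$. By \eqref{eq:ratio}, for $k\le k_0$,
\begin{equation}\label{eq:flow}
\psi(k)\le\sum_{j\ge0}4^jP_0(k)\,\frac\lambda2\,8^{-j}=\lambda P_0(k)\le8\lambda P_1(k+1).
\end{equation}

\emph{Step 3: Other equilibria.} Condition on $Z_t=k\le k_0+1$, and let $l\in\{2,3\}$. Consider the event that exactly $l$ of the remaining shocks are at most $\beta_t(k+1)/N$, and that all the other remaining shocks exceed $\beta_t(k+l)/N$. On this event, adding those $l$ links gives another equilibrium. Between $N/8$ and $N/2$ shocks remain, so the hazard bounds show that the event has conditional probability at least some $c_1=c_1(\beta)>0$ for large $N$. Set $\lambda_0\coloneqq\min(1/100,c_1/8)$.

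\emph{Step 4: The two rules.} Both rules select the least equilibrium, with the following exceptions for each $0\le k\le k_0$. Under $\beta_0$, probability mass $\psi(k)$ is moved from size $k$ to size $k+3$. Under $\beta_1$, mass $\psi(k)$ is moved from size $k+1$ to size $k+3$. By \eqref{eq:flow}, both moves can be made by randomizing on the events of Step 3.

Let $\psi_0(k)\coloneqq\psi(k)\ind\{k\le k_0\}$. The resulting probabilities of size $k$ are
\[
P_0(k)-\psi_0(k)+\psi_0(k-3)\qquad\text{and}\qquad P_1(k)-\psi_0(k-1)+\psi_0(k-3).
\]
Since $P_1(k)-P_0(k)=\psi(k-1)-\psi(k)$, the two laws are within $\sum_{k>k_0}\psi(k)\le M\,\P(Z_1>k_0)$ in total variation. Finally, $Z_1$ is at most the number of shocks below $\beta_1/2$, and $F(\beta_1/2)<0.6$. By Hoeffding's inequality, the bound is exponentially small.\hfill$\square$

\subsection{Proof of Proposition \ref{prop:prim}}

For nonrandom thresholds $b$, the index $\pi_e(\ind\{\varepsilon\le b\})$ is a constant plus an average of independent bounded terms, and its mean is $\pi_e(F(b))$. By Hoeffding's inequality,
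\begin{equation}\label{eq:hoeff}
\|\pi(\ind\{\varepsilon\le b\})-\pi(F(b))\|_\infty\le N^{-1/2}\log N\qquad\text{w.o.p.}
\end{equation}

\emph{Part (ii).} Every equilibrium satisfies $\pi(y)\ge\pi(0)$. If $\pi(y)\ge b$, then $y\ge\ind\{\varepsilon\le b\}$. Induction with \eqref{eq:hoeff} shows that, w.o.p., every equilibrium satisfies $\pi(y)\ge\pi(\Phi^t(0))-o(1)\iota\ge\bar\pi-\eta\iota$. The least equilibrium lies below $Y^-\in\Eq$, so it belongs to $\Eq$. The upper bound is symmetric, and the two bounds together cover all equilibria.

\emph{Part (i).} The map $\Phi$ is a contraction with modulus $1-1/C_0$, and $\|J\Lambda\|_\infty\le1-1/C_0$. Hence Assumption \ref{ass:reg} (iv) and both conditions in (ii) hold.

\emph{Part (iii).} On vectors that depend only on types, $b\mapsto\pi(F(b))$ is a monotone map in fixed dimension. It converges with its derivatives to a limit map. The least fixed point $b(c)$ of the limit map is the limit of the iterates from $\pi(0)$. It is nondecreasing in $c$, and hence differentiable at almost every $c$. At such a point, $b'(c)\ge0$ and $b'(c)=Tb'(c)+\iota$, where $T\ge0$ is the Jacobian of the limit map. Thus $T$ has norm less than one in the maximum norm weighted by $b'(c)$.

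For large $N$, the finite-$N$ map is therefore a contraction of a fixed small ball around $b(c)$ into itself, with a modulus that does not depend on $N$. Its iterates from $\pi(0)$ enter the ball within a fixed number of steps and then converge geometrically to its least fixed point. Since $\|G\|_\infty=\|G\iota\|_\infty$ and $\iota$ depends only on types, the same modulus bounds $\|G\|_\infty$. The greatest solution is treated symmetrically.\hfill$\square$

\section{Proofs of the Lemmas}\label{app:lemmas}

\paragraph{Proof of Lemma \ref{lem:matrix}.} A dyad meets fewer than $2N$ dyads, and exactly four dyads meet both of two disjoint dyads. This gives the norm inequalities.

Let $\iota_k$ indicate the dyads that contain $k$, and let $k\notin e$. Then $(G\iota_k)_e$ is a sum over paths with nonnegative step weights from $J\Lambda$. Split each path at its first dyad that contains $k$. A dyad without $k$ meets only two dyads with $k$, so $(G\iota_k)_e\le\|G\|_\infty\,(C/N)\,\|G\|_\infty$. Since
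\[
0\le(G-I)_{e,kl}=(GJ\Lambda)_{e,kl}\le(C/N)(G\iota_k+G\iota_l)_e,
\]
the matrix $G-I$ is local.

Write $H\coloneqq D^\top\Omega D=H_1+H_2$, with $H_1$ its diagonal part. The diagonal entries are at least $cN$, and the other entries are bounded. Since $\|D\phi\|_2^2\ge(N-2)\|\phi\|_2^2$, the equation $H\phi=u$ implies $\|\phi\|_2\le CN^{-1/2}\|u\|_\infty$. Its $i$-th row then gives $cN|\phi_i|\le|u_i|+CN^{1/2}\|\phi\|_2\le C\|u\|_\infty$. Thus $\|H^{-1}\|_\infty\le C/N$, and $H^{-1}-H_1^{-1}=-H^{-1}H_2H_1^{-1}$ has entries $\bigO(N^{-2})$. Hence $Q$ is local, and the stated bounds follow.

Finally, the second term of $R_e^\pi$ equals $\sum_{e'}f_{e'}\mathrm{Cov}(J(y^*)_{ee'},J(y^*)_{e'e})$. Therefore
\[
r_e=(J\Lambda(G-I)J)_{ee}+\sum_{e'}f_{e'}\E[J(y^*)_{ee'}J(y^*)_{e'e}]\ge0,
\]
and $d\ge0$.\hfill$\square$

\paragraph{Proof of Lemma \ref{lem:loc}.} By \eqref{eq:w}, $\pi(F(\bar\pi\pm tw))=\bar\pi\pm t(w-\iota)+\bigO(t^2)$. Choose $\eta$ so that the remainder is at most $t/4$ for $t\le\eta$. Let $y$ be an equilibrium of the clipped game with $|\pi^{\rm c}(y)-\bar\pi|\le tw$, where $4N^{-1/2}\log N\le t\le\eta$. Then $y$ lies between the two networks $\ind\{\varepsilon\le\bar\pi\pm tw\}$. Monotonicity and \eqref{eq:hoeff} give
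\[
|\pi^{\rm c}(y)-\bar\pi|\le|\pi(y)-\bar\pi|\le t(w-\iota/2)\le\big(1-1/(2C_0)\big)tw.
\]
Start from $t=\eta$ and repeat. This uses \eqref{eq:hoeff} for $\bigO(\log N)$ nonrandom threshold vectors and yields the stated bound. Clipping is then inactive, so $y\in\Eq$. Conversely, every element of $\Eq$ is an equilibrium of the clipped game.\hfill$\square$

\paragraph{Proof of Lemma \ref{lem:row}.} Partition the dyads of $i$ into $\bigO(N^{1/4})$ sets $S$ of size at most $N^{3/4}$. The variables $c_k^S$ and $u_{ik}^S$ are independent of the shocks in $S$, and $u_{ik}-u_{ik}^S\prec N^{-5/8}$. We bound the contribution of one set, applying concentration inequalities conditionally on the shocks outside it. Summing over the sets then gives the claims.

(i) Replacing $c_k$ by $c_k^S$ costs $\Op(N^{5/8})$. The remaining sum is $\Op(N^{3/8})$ by Hoeffding's inequality.

(ii) W.o.p., the count is at most the number of $ik\in S$ with $|\varepsilon_{ik}-\bar\pi_{ik}-u_{ik}^S|\le2N^{-5/8+\kappa}$. This number is $\Op(N^{1/8+\kappa})$ by Bernstein's inequality.

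(iii) By the argument for (ii), replacing $u$ by $u^S$ costs $\Op(N^{1/8})$. The variables $a_{ik}(u^S)-f_{ik}u_{ik}^S$, $ik\in S$, are conditionally independent. They have size $\Op(1)$, means $\Op(N^{-1})$, and absolute first and second moments $\Op(N^{-1/2})$. Their absolute values thus sum to $\Op(N^{1/4})$, so replacing $c_k$ by $c_k^S$ costs $\Op(N^{1/8})$. The remaining sum is $\Op(N^{1/8})$ by Bernstein's inequality.\hfill$\square$

\paragraph{Proof of Lemma \ref{lem:lin}.} Let the entries of $N^{1/2}u$ be regular. We first show that
\begin{equation}\label{eq:response}
z(y^*+a(u))-z(p)=\zeta^z+J_z\Lambda u+\Op(N^{-5/8}).
\end{equation}
By \eqref{eq:quad}, the left side equals $\zeta^z+J_z(y^*)a(u)+\Psi_z(a(u))$. For every $\kappa>0$, w.o.p.
\begin{equation}\label{eq:envelope}
|a_e(u)|\le\ind\{|\varepsilon_e-\bar\pi_e|\le N^{-1/2+\kappa}\}.
\end{equation}
These indicators are independent, so Bernstein's inequality gives $\Psi_z(a(u))\prec N^{-1}$. Next, $NJ_z(y^*)_{ij,ik}=N(J_z)_{ij,ik}+q^z_{ijk}\xi_{jk}$ is bounded and involves no dyad of $i$, so it is $i$-regular. Lemma \ref{lem:row} (iii), applied to $i$ and to $j$, gives $J_z(y^*)(a(u)-\Lambda u)\prec N^{-5/8}$. Lastly,
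\[
\big((J_z(y^*)-J_z)\Lambda u\big)_{ij}=\frac1N\sum_kq^z_{ijk}\big(\xi_{jk}f_{ik}u_{ik}+\xi_{ik}f_{jk}u_{jk}\big)\prec N^{-5/8}
\]
by Lemma \ref{lem:row} (i). This proves \eqref{eq:response}.

Let $t\le t_0\coloneqq N^{-1/2}\log^2N$ be nonrandom, and suppose that $y\in\Eq$ satisfies $|\delta-\delta^\circ|\le tw$. Since $y=y^*+a(\delta)$, it lies between the two networks $y^*+a(\delta^\circ\pm tw)$. Monotonicity, \eqref{eq:response}, and \eqref{eq:w} give
\[
|\delta-\delta^\circ|\le t(w-\iota)+\Op(N^{-5/8}),
\]
with a remainder that does not depend on $y$. While $t\ge N^{-5/8+\kappa}$, the right side is w.o.p.\ at most $(1-1/(2C_0))tw$. The hypothesis holds w.o.p.\ at $t_0$, by Lemma \ref{lem:loc} and \eqref{eq:hoeff}. After $\bigO(\log N)$ steps, we obtain $\delta-\delta^\circ\prec N^{-5/8}$.

By Lemma \ref{lem:row} (ii), every $y\in\Eq$ therefore differs from $y^*+a(\delta^\circ)$ in $\Op(N^{3/8})$ links per agent. Together with \eqref{eq:response} at $u=\delta^\circ$, this proves (i). Together with Lemma \ref{lem:row} (iii), it proves the first bound in (ii). The other two follow from $\rho-\xi=a-\Lambda\delta^\circ+\Op(N^{-5/8})$ and Lemma \ref{lem:row} (i). For (iii), note that \eqref{eq:envelope} also holds for $a$, and that $|\rho-\xi|\le|a|+C|\delta|$. Also, $\sum_kg_k\xi_{ik}\prec N^{1/2}$.\hfill$\square$

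\paragraph{Proof of Lemma \ref{lem:second}.} (i) Changing one $\xi_e$ changes $\zeta^z$ by $\bigO(1)$ in $\ell_1$ norm. By Lemma \ref{lem:matrix}, the same holds for $u$ and $v$. Their entries are bounded and $\Op(N^{-1/2})$. By the Efron--Stein inequality, the variance of the sum is $\bigO(N^{1+\kappa})$ for every $\kappa>0$. The part of $z^\circ$ that is linear in $\xi$ is $J_z(I-\Lambda J)^{-1}\xi$, and the quadratic part is uncorrelated with $\chi^\circ$. The two moments follow from $h\sigma^2=f$ and $Q\Omega Q=Q$.

(ii) Each $Nu_ev_e$ is regular. Apply Lemma \ref{lem:lin} (ii) and sum over agents.

(iii) By Lemma \ref{lem:lin} (ii), replacing $\rho$ by $\xi$ costs $\Op(N^{7/8})$. The resulting quadratic form has the stated mean, and its variance is at most $C\sum_{e,e'}Q_{ee'}^2=\bigO(N)$.

(iv) By Lemma \ref{lem:lin}, both $\sum_eg_e(\rho_e-\xi_e)z_e^\circ$ and $\sum_eg_e(\rho_e-\xi_e)(\tilde z_e-z_e^\circ)$ are $\Op(N^{7/8})$. We may thus replace $\rho$ by $\xi$. Let $c\coloneqq J_z(y^*)^\top\diag(g_e)\xi$. By \eqref{eq:quad},
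\begin{equation}\label{eq:three}
\sum_eg_e\xi_e\tilde z_e=\sum_eg_e\xi_e\zeta_e^z+c^\top a+\frac1N\sum_k\sum_{ij\not\ni k}g_{ij}q^z_{ijk}\xi_{ij}a_{ik}a_{jk}.
\end{equation}
The first term is a multilinear polynomial in $\xi$ without constant term. It has $\bigO(N^3)$ coefficients of size $\bigO(1/N)$, so it is $\bigO_P(N^{1/2})$.

For the third term, fix $k$ and let $L\coloneqq N^{1/2+\kappa}$. W.o.p., the vector $(a_{ik})_i$ has at most $L$ nonzero entries, each equal to $\pm1$. There are at most $(3N)^L$ such vectors. For a fixed one, the inner sum exceeds $L^{3/2}\log N$ in absolute value with probability at most $2\exp(-L\log^2N/C)$. By a union bound, the third term is $\Op(N^{3/4})$.

For the second term, write $c=J_z^\top\diag(g_e)\xi+c^{(2)}$, where
\[
c^{(2)}_{ik}\coloneqq\frac1N\sum_j\big(g_{ij}q^z_{ijk}+g_{kj}q^z_{kji}\big)\xi_{ij}\xi_{jk}.
\]
The entries of $N^{1/2}c$ are regular by \eqref{eq:basic}. Lemma \ref{lem:lin} (ii) gives $c^\top a=c^\top\Lambda\delta^\circ+\Op(N^{7/8})$. By the argument for (i), $c^\top\Lambda\delta^\circ$ is within $o_P(N)$ of its mean. To compute the mean, recall that $\delta^\circ=GJ\xi+G\Psi_\pi(\xi)$. The two linear parts contribute $\sum_eg_e\sigma_e^2(J_z\Lambda GJ)_{ee}$. The monomial $\xi_{ij}\xi_{jk}$ occurs only in entry $ik$ of $c^{(2)}$ and of $\Psi_\pi(\xi)$. Hence the two quadratic parts contribute
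\[
\frac1{N^2}\sum_{ik\in\mathcal D}f_{ik}G_{ik,ik}\sum_j\big(g_{ij}q^z_{ijk}+g_{kj}q^z_{kji}\big)q^\pi_{ikj}\sigma_{ij}^2\sigma_{jk}^2.
\]
Use $G_{ee}=1+\bigO(1/N)$ and $q_{ijk}=q_{jik}$, and collect the coefficient of $g_{ij}\sigma_{ij}^2$. This gives the second term of \eqref{eq:R}, with a total error of $\bigO(1)$.\hfill$\square$

\paragraph{Proof of Lemma \ref{lem:resid}.} \emph{Step 1: An exact moment condition.} Let $y^{(e)}$ be the least equilibrium of the clipped game in which link $e$ is forbidden, and let $\theta_e\coloneqq\pi_e^{\rm c}(y^{(e)})$. This threshold does not depend on $\varepsilon_e$, and $y^{(e)}\le Y^-$. If $\varepsilon_e>\theta_e$, then $y^{(e)}$ is an equilibrium of the unrestricted clipped game, so $Y^-=y^{(e)}$. If $\varepsilon_e\le\theta_e$, then $Y_e^-=1$. With $L_e(t)\coloneqq\ind\{\varepsilon_e>t\}/(1-F(t))$, both cases give
\begin{equation}\label{eq:exact}
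\frac{Y_e^--F(\pi_e^{\rm c}(Y^-))}{1-F(\pi_e^{\rm c}(Y^-))}=1-L_e(\theta_e)=\frac{\xi_e}{1-p_e}-\mu_e,\qquad\mu_e\coloneqq L_e(\theta_e)-L_e(\bar\pi_e).
\end{equation}
Since $\E[L_e(t)]=1$ for every $t$, the variable $\mu_e$ has mean zero given the other shocks.

\emph{Step 2: The $\mu_e$ are uncorrelated.} Fix $e\ne e'$ and condition on all other shocks. Let $t_e$ and $t_{e'}$ be the clipped indices of $e$ and $e'$ in the least equilibrium in which both links are forbidden. Then $\theta_e\ge t_e$. Step 1, applied to the game without $e$, shows that $\theta_e=t_e$ if $\varepsilon_{e'}>t_{e'}$. Write $\mu_e=\mu_e^0+\mu_e^1$, where
\[
\mu_e^0\coloneqq L_e(t_e)-L_e(\bar\pi_e),\qquad\mu_e^1\coloneqq L_e(\theta_e)-L_e(t_e),
\]
and split $\mu_{e'}$ in the same way. The variable $\mu_e^0$ depends only on $\varepsilon_e$, and both parts of $\mu_{e'}$ have mean zero given $\varepsilon_e$. The same holds with $e$ and $e'$ exchanged. Hence $\E[\mu_e\mu_{e'}]=\E[\mu_e^1\mu_{e'}^1]$.

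Now $\mu_e^1\ne0$ requires $\varepsilon_e>t_e$ and $\varepsilon_{e'}\le t_{e'}$, whereas $\mu_{e'}^1\ne0$ requires the opposite inequalities. The product $\mu_e^1\mu_{e'}^1$ is therefore zero.

\emph{Step 3: Proof of \eqref{eq:low} and \eqref{eq:high}.} Given the other shocks, the event $\{\varepsilon_e>\theta_e\}$ has probability bounded away from zero. On this event, $\theta_e=\pi_e^{\rm c}(Y^-)$. By Lemma \ref{lem:loc}, uniformly in $e$,
\[
\E[\mu_e^2]\le C\,\E|\theta_e-\bar\pi_e|\le C\,\E|\pi_e^{\rm c}(Y^-)-\bar\pi_e|=o(1).
\]
By Step 2, $\sum_eg_e(1-p_e)\mu_e=o_P(N)$. Clipping is inactive w.o.p., so \eqref{eq:exact} yields, at $y=Y^-$,
\[
\sum_eg_e\rho_e\,\frac{1-p_e}{1-F(\bar\pi_e+\delta_e)}=g^\top\xi+o_P(N).
\]
The fraction equals $1+f_e\delta_e/(1-p_e)+b_e(\delta_e^\circ)^2+\Op(N^{-9/8})$, with bounded nonrandom $b_e$. The quadratic term is negligible by Lemma \ref{lem:second} (ii). By Lemma \ref{lem:second} (iv), the linear term contributes $\sum_eg_ep_ef_er_e+o_P(N)$. This proves \eqref{eq:low}.

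For $Y^+$, exchange the roles of links and non-links. That is, force links to be present, and use $\ind\{\varepsilon_e\le t\}/F(t)$ in place of $L_e(t)$. The fraction becomes $p_e/F(\bar\pi_e+\delta_e)$, whose linear term is $-f_e\delta_e/p_e$. This proves \eqref{eq:high}.

\emph{Step 4: Proof of \eqref{eq:mid}.} Let $u\coloneqq y-Y^-$ and $\bar y\coloneqq(y+Y^-)/2$. Since $\pi$ is quadratic, $\pi(y)-\pi(Y^-)=J(\bar y)u$. Both indices are within $\Op(N^{-1/2})$ of $\bar\pi$, and $\|J(\bar y)\|_1\le C$. By the mean value theorem,
\[
g^\top\big(\rho(y)-\rho(Y^-)\big)=g^\top\big(I-\Lambda J(\bar y)\big)u+\Op(N^{-1/2})\,\|u\|_1.
\]
Entry $ik$ of $(J(\bar y)-J)^\top\Lambda g$ is $N^{-1}$ times a sum of the entries of $\bar y-p$ over dyads of $i$ and of $k$, with bounded nonrandom weights. It is $\Op(N^{-1/2})$ by Lemma \ref{lem:lin} (iii). Since $\|u\|_1\prec N^{11/8}$, the claim follows.\hfill$\square$

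\paragraph{Proof of Lemma \ref{lem:rates}.} Let $Z\coloneqq(\ddot X+\tilde X,\,D)$. The indices considered in \eqref{eq:est} can be written as $\pi(y)+Z\binom b\phi$, where $b=\beta-\beta^0$ and $\phi\in\mathbb R^N$. We have $\ddot X^\top\Omega D=0$ and $\tilde X\prec N^{-1/2}$. By Assumption \ref{ass:reg} (v), w.o.p.
\begin{equation}\label{eq:coercive}
\Big\|Z\binom b\phi\Big\|_2^2\ge c\big(N^2\|b\|_2^2+N\|\phi\|_2^2\big)\qquad\text{for all }b,\phi.
\end{equation}

\emph{Step 1: Existence.} Take a fixed compact interval that contains every $\pi_e(y)$ with a margin of one. Outside it, replace $\ell(y_e,\cdot)$ by its quadratic extension. The modified criterion is strongly concave and has a unique maximizer $(b,\phi)$. By the mean value theorem,
\[
Z^\top\diag(\nu_e)Z\binom b\phi=Z^\top\diag\big(h(\pi_e(y))\big)\rho,\qquad c\le\nu_e\le C.
\]
By Lemmas \ref{lem:loc} and \ref{lem:lin} (iii), the first $K$ entries on the right are $\Op(N^{3/2})$, and the others are $\Op(N^{1/2})$. Multiplying by $(b^\top,\phi^\top)$ and using \eqref{eq:coercive} gives $\|b\|_2\prec N^{-1/2}$ and $\|\phi\|_2\prec1$. The equation for agent $i$ then gives
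\[
cN|\phi_i|\le\Op(N^{1/2})+CN\|b\|_2+CN^{1/2}\|\phi\|_2\prec N^{1/2}.
\]
The fitted indices thus lie in the interior of the interval. By strict concavity, $(b,\phi)$ is the unique maximizer of the original criterion, and $\chi=Z\binom b\phi\prec N^{-1/2}$.

\emph{Step 2: The common parameters.} By \eqref{eq:score}, the first-order conditions for $b$ read
\[
nWb=\sum_e\rho_e\big\{h_e\ddot x_e+h_e\tilde x_e+h_e'(\delta_e+\chi_e)\ddot x_e\big\}+\Op(N).
\]
By Lemma \ref{lem:lin} (i) and (ii), both $g^\top\rho$ and $\sum_eg_e\rho_e\tilde z_e$ are $\Op(N^{11/8})$. By Lemma \ref{lem:lin} (iii),
\begin{equation}\label{eq:rhochi}
\sum_eg_e\rho_e\chi_e=\sum_i\phi_i\sum_kg_{ik}\rho_{ik}+\Op(N^{3/2})\,\|b\|_2\prec N.
\end{equation}
Hence $b\prec N^{-5/8}$.

\emph{Step 3: The fixed effects.} Let $H=D^\top\Omega D$ and $\phi^\circ\coloneqq H^{-1}D^\top\diag(h_e)\xi$, so that $\chi^\circ=D\phi^\circ$. By \eqref{eq:score}, Lemma \ref{lem:lin}, and Step 2, the first-order condition for agent $i$ reads
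\[
\big(H(\phi-\phi^\circ)\big)_i=\sum_kh_{ik}'\xi_{ik}\phi_k+\Op(N^{3/8}).
\]
The matrix $(h_{ik}'\xi_{ik})$ has spectral norm $\Op(N^{1/2})$, and $\|\phi\|_2\prec1$. Hence $\|H(\phi-\phi^\circ)\|_2\prec N^{7/8}$, and so $\|\phi-\phi^\circ\|_1\prec N^{3/8}$. Together with Step 2, this gives $\|\chi-\chi^\circ\|_1\prec N^{11/8}$. The last claim follows from the decomposition in \eqref{eq:rhochi}, with $\phi-\phi^\circ$ in place of $\phi$.\hfill$\square$

\end{document}
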